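\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\w}{\omega}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\begin{document}

\title[Finite symplectomorphism groups of $\CP^2$]{Negative spheres in the quotient and the finite symplectomorphism groups of $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group of symplectomorphisms of $\CP^2$. We prove that $G$ is conjugate, by a symplectomorphism, to a subgroup of $PU(3)$. For the primitive groups, the negative spheres in a resolved quotient force a ruling whose fibres carry four marked points. Their cross-ratio has the largest possible degree, and this produces an invariant complex structure. As an application, for all but finitely many finite groups, every symplectic action on a rational surface is holomorphic.
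\end{abstract}
\maketitle

\section{Introduction}

Let $\w$ be the Fubini--Study form on $\CP^2$. Gromov \cite{Gr} proved that the inclusion $PU(3)\subset Symp(\CP^2,\w)$ is a homotopy equivalence. In a connected Lie group, a compact subgroup with this property contains a conjugate of every compact subgroup. The \emph{linearity problem} asks whether the same is true here. It is true for circle subgroups, by Karshon's classification \cite{Ka}. For finite subgroups there is no moment map, and the problem has remained open.

Wilczy\'nski \cite{Wi} and Hambleton--Lee \cite{HL} showed that such a finite group is abstractly isomorphic to a subgroup of $PU(3)$. This does not identify the action. Chen has studied the problem through pseudoholomorphic curves in orbifolds, obtaining linearity for special solvable groups, cyclic groups among them; see the survey \cite{C1}. Chen, Li and Wu \cite{CLW} asked more generally whether symplectic finite group actions on rational surfaces all come from complex geometry, and proved an equivariant minimal model theorem. As far as we know, linearity was not known, even up to diffeomorphism, for general monomial groups or for the groups of Hesse, Klein and Valentiner.

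\subsection{Linearity of finite subgroups}

\begin{thm}\label{main}
Every finite subgroup of $Symp(\CP^2,\w)$ is conjugate in $Symp(\CP^2,\w)$ to a subgroup of $PU(3)$.
\end{thm}

\begin{cor}\label{classes}
For every finite group $G$, conjugacy classes of homomorphisms $G\to Symp(\CP^2,\w)$ correspond bijectively to conjugacy classes of homomorphisms $G\to PU(3)$.
\end{cor}

\subsection{Application to rational surfaces}
The next result answers the question of Chen, Li and Wu for all but finitely many groups.

\begin{thm}\label{rational}
Let $G$ be a finite group of symplectomorphisms of a rational surface $(X,\w)$. Suppose that $X$ cannot be blown down equivariantly, up to invariant deformation, to a monotone surface $X'$ with $7\le\chi(X')\le 11$ and $\operatorname{rank}H^2(X')^G=1$. Then $X$ has a $G$-invariant complex structure, and $\w$ is joined to a K\"ahler form by a path of $G$-invariant symplectic forms.

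The hypothesis holds whenever $G$ is not isomorphic to a subgroup of the Weyl group $W(E_8)$.
\end{thm}

\subsection{Invariant almost complex structures and prime subsets}
J.~Li and T.-J.~Li \cite{LL} divide the tamed almost complex structures on a rational surface into \emph{prime subsets}, according to which spheres of square at most $-2$ are holomorphic. On a prime subset, area and adjunction leave a short list of possible curves, and pairing with the canonical class controls every degeneration.

A similar situation arises on a resolved quotient $Z$ of $\CP^2$. An invariant almost complex structure, made integrable near the fixed loci, descends to $Z$. It lies in the prime subset labelled by the curves of the resolution. We show that this forces a ruling of $Z$, and determines the reducible fibres and the position of the branch curve. A general fibre has four marked points. The degree of their cross-ratio equals minus the Euler characteristic of its domain. By the equality case of Kneser's inequality \cite{Kn}, the cross-ratio is homotopic to a covering, and this lets us deform the almost complex structure to an integrable one.

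Several ingredients are borrowed. Resolved quotients are used in \cite{C2}, and rulings of symplectic weighted projective planes are studied in \cite{LN}. Singular sets of group actions on $\CP^2$ are studied in \cite{HLM}. For linear actions our rulings are classical pencils of invariant curves, and the resulting coverings are familiar from algebraic solutions of Painlev\'e VI \cite{DM,Bo}. The passage from a hexagon to a quadric in Section 3 is a classical birational link \cite{DI}. The case of a group with a fixed point is essentially known, and is included for completeness.

\bigskip
\noindent{\bf Notation.}\\
$\bullet$ $3^2{:}2$ is the extension of $(\ZZ/3)^2$ by an involution acting as $-1$, and $7{:}3$ is the non-abelian group of order $21$.\\
$\bullet$ $D_{2n}$ is the dihedral group of order $2n$, with $D_4=(\ZZ/2)^2$.\\
$\bullet$ $[b_1,\dots,b_l]$ is a chain of spheres with squares $-b_1,\dots,-b_l$.\\
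$\bullet$ $K$ is the canonical class. We identify $H_2$ with $H^2$.

\section{Tamed almost complex structures with finite symmetry}

In this section we reduce linearity to a statement about almost complex structures, and show how that statement behaves under blow-ups. We call $J$ \emph{tamed} if some symplectic form tames it.

\begin{dfn}
A {\bf $G$-surface} is a closed connected $4$-manifold with an action of a finite group $G$ and an invariant tamed almost complex structure $J$. It is {\bf standard} if $J$ is joined to an integrable structure by a smooth path of invariant tamed structures.
\end{dfn}

\subsection{General facts on $J$-holomorphic curves}
We use positivity of intersections and the adjunction inequality freely. For a tamed $J$ on $(\CP^2,\w)$, two distinct points lie on a unique $J$-line \cite{Gr}.

\begin{thm}[Rulings, \cite{Gr,Mc}]\label{ruling}
Let $(M,J)$ be a closed tamed $4$-manifold containing an embedded $J$-sphere of square zero, in the class $F$. Call the images of genus zero stable maps in this class {\bf fibres}.
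\begin{enumerate}
\item $M$ is the disjoint union of the fibres. The irreducible fibres are embedded and form a smooth sphere bundle.
\item Each component of a reducible fibre has negative square. If the reducible fibres have $c_1,c_2,\dots$ components, then $\sum(c_i-1)\le b_2(M)-2$.
\end{enumerate}
\end{thm}

Part (2) is Zariski's lemma applied in $F^\perp/F$. Note that an irreducible $J$-curve orthogonal to $F$ lies in a fibre. If $J$ is integrable near a smooth fibre, the ruling near it is a holomorphic product. The same holds after contraction for a reducible fibre which blows down to a smooth one.

\begin{thm}[\cite{Ta,LiL}; see also \cite{Zh}]\label{SW}
Let $(M,J)$ be a closed tamed $4$-manifold with $b_1=0$ and $b^+=1$. Let $F$ be an integral class with $F^2-K\cdot F=2$. Suppose that $K-F$ is neither zero nor the class of an effective $J$-holomorphic cycle. Then every point lies on an effective $J$-holomorphic cycle in the class $F$.
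\end{thm}

\subsection{Paths and local modifications}

\begin{lma}\label{interp}
Suppose $\w$ tames $J_0$ and $J_1$, and put $A=(1-s)J_0+sJ_1$. Then
$$J_s=\frac2\pi\int_0^\infty A(t^2-A^2)^{-1}\,dt$$
is a path of $\w$-tamed almost complex structures from $J_0$ to $J_1$. It preserves every subspace preserved by both $J_0$ and $J_1$.
\end{lma}

\begin{proof}
Since $\w(v,Av)>0$ for $v\ne0$, the map $A$ has no real eigenvalue. The integral is $A(-A^2)^{-1/2}$, which has square $-1$ and is a polynomial in $A$ at each point. If $v=(t^2-A^2)u\neq0$, then $\w(v,Au)=t^2\w(u,Au)+\w(Au,A^2u)>0$.
\end{proof}

The formula is equivariant, and $s$ may be a function on $M$. In particular, whether a symplectic action is standard does not depend on the invariant $\w$-tamed $J$ that we choose.

\begin{lma}\label{moser}
Let $(M,J)$ be a standard $G$-surface with $b_1=0$, and let $\w$ be an invariant taming form. Then $\w$ is joined by invariant symplectic forms to a K\"ahler form for an invariant complex structure. If $(M,\w)=(\CP^2,\w)$, then $G$ is symplectically conjugate into $PU(3)$.
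\end{lma}

\begin{proof}
Taming is an open convex condition on the form. A partition of unity in $s$ and averaging give invariant forms $\w_s$ taming $J_s$, with $\w_0=\w$. The complex surface $(M,J_1)$ is K\"ahler because $b_1=0$, so we may take $\w_1$ to be any invariant K\"ahler form.

On $\CP^2$ the number $c_1\cdot[\w_s]$ stays positive. So $-K$ is ample and divisible by $3$, and $(M,J_1)$ is the projective plane. Take $\w_1$ to be an invariant Fubini--Study form. Rescale the $\w_s$ into one class and apply the equivariant Moser argument.
\end{proof}

\begin{lma}[cf.\ \cite{Si}]\label{int}
Let $(M,J)$ be a $G$-surface and $P$ a finite invariant set. Each of the following can be achieved by an invariant, arbitrarily $C^0$-small change of $J$.
\begin{enumerate}
\item $J$ becomes integrable near $P$. A given invariant $J$-curve with only transverse double points stays holomorphic.
\item Let $C$ be a closed invariant immersed $J$-curve whose multiple points lie in $P$, and let $J$ be integrable near $P$. Then $J$ becomes integrable near $C$, and $C$ stays holomorphic. The change is supported arbitrarily close to $C$, outside a fixed neighbourhood of $P$.
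\end{enumerate}
\end{lma}

\begin{proof}
For (1), take equivariant charts in which the branches are linear, and use Lemma \ref{interp} to interpolate between $J$ and its value at the origin.

For (2), each branch at a point of $P$ is $\{t=0\}$ in holomorphic coordinates $(\zeta,t)$ on which its stabilizer acts diagonally. Extend these charts to an equivariant tubular neighbourhood map for the immersed curve, complex linear along the zero section. Extend the holomorphic structure that they define on the normal bundle, invariantly. The complex structure of the total space agrees with $J$ along $C$ and near $P$. Interpolate in a thin tube.
\end{proof}

The next lemma is the argument of Thurston and Gompf \cite{Go}. It follows from compactness of the unit tangent bundle.

\begin{lma}\label{thurston}
Let $\w$ tame $J$, and let $J'$ be another almost complex structure. Let $\tau$ be a closed $2$-form with $\tau(v,Jv)\ge0$ and $\tau(v,J'v)\ge0$ for all $v$. Suppose that $\w(v,J'v)>0$ whenever $v\ne0$ and $\tau(v,J'v)=0$. Then, on any compact set, $\w+c\tau$ tames both $J$ and $J'$ for large $c$. \qed
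\end{lma}

\subsection{Blow-ups and branched covers}

\begin{lma}\label{tame}
Let $f:M'\to M$ be a surjective, generically finite pseudoholomorphic map of closed connected almost complex $4$-manifolds. Suppose that the structures are integrable near the set of critical values and near its preimage. Then $M$ is tamed if and only if $M'$ is.
\end{lma}

\begin{proof}
By Sullivan's criterion \cite{Su}, $J$ is tamed if and only if there is no non-zero exact positive current of bidimension $(1,1)$.

Let $T$ be such a current on $M$. Near the critical values it has local plurisubharmonic potentials, and elsewhere $f$ is a covering. So $f^*T$ is defined. It is positive, non-zero, and in the class $f^*[T]=0$.

Conversely, let $\w$ tame $M$ and let $T'$ be an exact positive current on $M'$. Since $T'(f^*\w)=0$, the current is supported on the critical locus, which is a complex curve. By the support theorem it is a non-negative combination of irreducible curves. These have zero $f^*\w$-area, so $f$ contracts them. Contracted curves have negative definite intersection matrix, so $[T']=0$ gives $T'=0$.
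\end{proof}

\begin{prp}\label{blow}
Let $\widehat M\to M$ be a sequence of blow-ups of $G$-orbits in a $G$-surface, with $J$ integrable near the centres. Let $E$ be the exceptional divisor.
\begin{enumerate}
\item If $M$ is standard, then so is $\widehat M$.
\item Suppose that $\widehat M$ has an invariant integrable structure $J'$ for which all components of $E$ are holomorphic, and that one symplectic form tames both $J$ and $J'$. Then $M$ is standard.
\end{enumerate}
\end{prp}

\begin{proof}
(1) It suffices to treat one orbit. Given the path $J_s$, choose a smooth family of equivariant charts at the orbit, complex linear at the origin and holomorphic for $s=0,1$. Make $J_s$ constant near the origin of these charts, as in Lemma \ref{int}, and blow up. The resulting smooth family is tamed by Lemma \ref{tame}.

(2) Lemma \ref{interp} gives an invariant tamed path $J_s$ from $J$ to $J'$ along which $E$ is holomorphic. We push such a path through the last blow-up; induction then finishes the proof.

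Let $E_0$ be the exceptional locus of the last blow-up and $N$ its normal bundle. Each sphere of $E_0$ meets the rest of $E$ transversally in at most two points. For $s=0,1$, contract $E_0$ holomorphically and choose equivariant linearizing coordinates in which the remaining branches are axes. This gives holomorphic tubular neighbourhoods of $E_0$. Extend them to a smooth family of equivariant tubular neighbourhoods, $J_s$-linear along $E_0$, which send the fibres over the nodes into $E$. Also extend the two holomorphic structures on $N$ to a smooth invariant family.

As in Lemma \ref{int}, a small change of $J_s$ makes these neighbourhoods holomorphic for all $s$. It is trivial for $s=0,1$ and keeps $E$ holomorphic. Over each sphere, $N$ is the blow-up of the vector space $H^0(N^*)^*$, which depends smoothly on $s$. Contracting $E_0$ therefore gives a smooth family of almost complex $G$-manifolds with normal crossing divisors. They are tamed by Lemma \ref{tame}. An equivariant trivialization of this family of pairs gives the required path.
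\end{proof}

\section{Groups preserving a ruling, a point or a cycle of spheres}

In this section we treat the groups that are not primitive, and list those that remain.

\subsection{Rulings and fixed points}

\begin{prp}\label{conic}
A $G$-surface with an invariant ruling, all of whose reducible fibres are pairs of $(-1)$-spheres, is standard.
\end{prp}

\begin{proof}
Make $J$ integrable near the reducible fibres. The ruling is then a smooth equivariant map $p:M\to B$, holomorphic over small discs about the singular values. Extend the complex structure of these discs invariantly to $B$.

Away from the singular values, the complex structures of the fibres make $p$ a bundle with structure group $PGL_2(\CC)$. Since $B$ is a curve, each connection defines an integrable structure on the total space. Choose a connection which induces $J$ over smaller punctured discs, and average it over $G$. This defines an invariant integrable $J'$. Lemma \ref{thurston} applies, with $\tau$ the pull-back of an area form on $B$.
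\end{proof}

\begin{cor}\label{fixed}
A finite subgroup of $Symp(\CP^2,\w)$ with a fixed point is conjugate into $PU(3)$. In particular, this holds for every cyclic subgroup.
\end{cor}

\begin{proof}
Make $J$ integrable near the fixed point and blow it up. The lines through the point give an invariant ruling without reducible fibres, and the exceptional sphere is a section. In the last proof, choose the connection to preserve this section. Then apply Proposition \ref{blow}(2) and Lemma \ref{moser}. Each symplectomorphism has Lefschetz number $3$, so it has a fixed point.
\end{proof}

Thus a non-trivial element of finite order fixes either three points, or a point and a line. For an involution the second case holds, and we speak of its \emph{centre} and its \emph{axis}.

\subsection{Triangles and hexagons}

\begin{prp}\label{cycle}
Let $M$ be a $G$-surface with $b_1=0$. Let $D$ be an invariant cycle of embedded $J$-spheres which spans $H_2(M;\QQ)$. Assume that $D$ is a triangle of $(+1)$-spheres or a hexagon of $(-1)$-spheres, and that some element of $G$ rotates it by a third of a turn. Then $M$ is standard.
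\end{prp}

\begin{proof}
We may assume that $G$ acts effectively and that $J$ is integrable near $D$. Let $A$ be the subgroup preserving every side, and put $\bar G=G/A$.

\smallskip\noindent{\bf Step 1: the quotient by $A$.}
Let $a\in A$ be non-trivial. A curve fixed by $a$ meets $D$, and the local linear form of $a$ at the meeting point shows that the curve is a side. Both $Fix(a)$ and $Fix(a)\cap D$ have Euler characteristic $\chi(M)$. Hence $A$ acts freely outside $D$.

At each node, $A$ acts diagonally in holomorphic coordinates whose axes are the sides. Suppose its tangent and normal characters at one end of a side of square $b$ are $(\alpha,\beta)$. Then at the other end they are $(\alpha^{-1},\beta\alpha^{-b})$. These are the gluing rules of the toric surface whose boundary has the type of $D$. So $A=L/L_0$, where $L_0$ is the lattice of its fan and $L\supset L_0$ is a finer lattice. The group $\bar G$ acts faithfully on the fan and preserves $L$. It contains a rotation $\sigma$ of order $3$. Therefore $L$ is hexagonal, and its six shortest vectors define a smooth invariant fan.

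Take a smooth invariant common refinement of the two fans, with respect to $L$. It defines a resolution of $M/A$ by toric modifications at the nodes. The boundary spheres have the same squares as in the toric model, since these are computed from the local data and the original squares. So we can contract the spheres not belonging to the hexagonal fan. We obtain an almost complex $\bar G$-manifold $W$, with $b_1=0$ and $b_2=4$, whose rational $H_2$ is spanned by a hexagon $D_1,\dots,D_6$ of $(-1)$-spheres. A further refinement, smooth for $L_0$, gives an equivariant blow-up $\widehat M$ of $M$ which maps to $W$. By Lemma \ref{tame}, $W$ is tamed.

\smallskip\noindent{\bf Step 2: passing to a quadric.}
The element $\sigma$ fixes no point of the hexagon, so it fixes no curve. Its trace on $H_2(W;\QQ)$ is $1$, so it has exactly three fixed points. The $2$-group $\bar G/\langle\sigma\rangle$ fixes one of them, say $q$. Make $J$ integrable near $q$.

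Each class $D_i+D_{i+1}$ defines a ruling. By Theorem \ref{ruling}(2), its only reducible fibres are $D_i\cup D_{i+1}$ and $D_{i+3}\cup D_{i+4}$. So the three rulings have smooth fibres through $q$. These meet pairwise only at $q$, transversally, and each meets one pair of opposite sides. Make $J$ integrable near them. Both changes of $J$ are supported away from the hexagon, so they lift to $M$.

Blow up $q$ and contract the proper transforms of these three fibres. The result is a $\bar G$-surface $W'$ with $b_2=2$. The six sides now have square zero. Each odd side meets each even side once, giving nine crossing points. The odd and the even sides define two rulings without reducible fibres. The exceptional sphere of $q$ becomes a common section $\Delta$. By positivity of intersections, the two projections form a diffeomorphism
$$(p_1,p_2):W'\longrightarrow\Delta\times\Delta .$$
Let $J'$ be the product complex structure. It is invariant, and the sides and $\Delta$ are $J'$-holomorphic. The sum $\tau$ of the pull-backs of an area form by $p_1$ and $p_2$ tames both $J$ and $J'$. Each $p_i$ is $J$-holomorphic near the three sides which are its fibres. Hence $J'=J$ near the nine crossing points.

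\smallskip\noindent{\bf Step 3: lifting.}
Blow up $\widehat M$ at the points over $q$, and keep its name. We get a map $\pi:\widehat M\to W'$, which is a covering away from the sides. We claim that $J'$ lifts to a smooth integrable structure on $\widehat M$.

Over a neighbourhood of the nine points the lift is $J$. Over any other point of a side, say a fibre of $p_1$, there are $J$-holomorphic coordinates with $\pi(x,t)=(x^l,t)$ and $p_1\circ\pi=x^l$. Then $(x,p_2\circ\pi)$ is a smooth chart, and it defines the lift. If $l>1$, the lift agrees with $J$ on $\ker d\pi$.

Thus Lemma \ref{thurston} applies to $\pi^*\tau$. Every exceptional curve of $\widehat M\to M$ lies over a side or over $\Delta$, so it is holomorphic for the lift. Now apply Proposition \ref{blow}(2).
\end{proof}

\subsection{The remaining groups}
We use two known results. A finite group acting smoothly, effectively and homologically trivially on $\CP^2$ is isomorphic to a subgroup of $PGL_3(\CC)$ \cite{Wi,HL}. A non-trivial finite subgroup of $PGL_3(\CC)$ with no non-trivial abelian normal subgroup is $A_5$, $PSL_2(7)$ or $A_6$ (Blichfeldt's classification; see \cite{DI}).

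\begin{lma}\label{cases}
Let $G\subset Symp(\CP^2,\w)$ be finite and let $J$ be invariant and $\w$-tamed. Then one of the following holds.
\begin{enumerate}
\item $G$ fixes a point.
\item $G$ permutes the sides of a triangle of $J$-lines transitively.
\item $G$ has a normal subgroup $H\cong 3^2{:}2$, whose subgroup of order $9$ has no fixed point.
\item $G$ is $A_5$, $PSL_2(7)$ or $A_6$.
\end{enumerate}
\end{lma}

\begin{proof}
If $G$ is non-trivial and (4) fails, it has an abelian minimal normal subgroup $N$.

Suppose $N$ has a fixed point. By Corollary \ref{fixed}, $Fix(N)$ is a point and a line, or three points. So either (1) holds, or $G$ permutes three points transitively. They are not on a $J$-line, since $N$ would fix that line pointwise. This gives (2).

Suppose $N$ has no fixed point, and let $C$ be its centralizer in $G$. For each non-trivial $c\in C$ the set $Fix(c)$ is $N$-invariant. So it consists of three points permuted transitively by $N$. Choose a non-trivial $g\in N$, and $g'\in N$ acting freely on $Fix(g)$. The group $C$ acts on each of the disjoint triples $Fix(g)$ and $Fix(g')$ through $\ZZ/3$. No non-trivial element of $C$ fixes six points. Hence $C=N\cong(\ZZ/3)^2$.

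By minimality, $G/N$ is an irreducible subgroup of $GL_2(\mathbb F_3)$. A subgroup not containing $-1$ has order dividing $6$ and is reducible. So the preimage of $\{\pm1\}$ is the group $H$ in (3).
\end{proof}

\section{The prime subset of the resolved quotient}

In this section $X=\CP^2$ and $G$ is as in case (3) or (4) of Lemma \ref{cases}. In case (4) we put $H=G$. In each case the $r$ involutions of $H$ are conjugate.

\subsection{The singular set}
Choose a $G$-invariant $J$ which is integrable near all points with non-trivial stabilizer in $H$. This is possible by Lemma \ref{int}, since fixed curves are holomorphic for every invariant $J$. Then $Y=X/H$ is a normal complex surface near the images of these points. Let $Z$ be its minimal resolution. The group $G$ acts on $Z$. Some blow-up of $X$ maps to $Z$, so $Z$ is tamed by Lemma \ref{tame}. We call the curves contracted by $Z\to Y$ \emph{exceptional}. Let $R\subset Z$ be the proper transform of the image of the axes.

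\begin{table}[ht]
\centering
\begin{tabular}{||c|c|c|c|c|c|c||}
\hline\hline
$H$&$|H|$&$r$&singular points $n$ of $R$&exceptional chains&$k$&multiplicities $m$\\
\hline\hline
$3^2{:}2$&18&9&$3,3,3,3$&$[\underline2]$&3&none\\
$A_5$&60&15&$2,3,5$&$[2,2],\ [\underline2,3]$&6&3\\
$PSL_2(7)$&168&21&$3,4$&$[2]_0,\ [2,2],\ [2,\underline2,3]$&12&$2,3$\\
$A_6$&360&45&$3,3,4,5$&$[2]_0,\ [2,\underline3]$&12&2\\
\hline\hline
\end{tabular}
\smallskip
\caption{The underlined sphere is called $S$, and the sphere $[2]_0$ is called $e_0$. The last two columns are used in Section 4.2.}\label{T}
\end{table}

\begin{lma}\label{data}
The exceptional chains are those of Table \ref{T}. The curve $R$ is irreducible and rational. It has one singular point $v^2=u^n$ for each $n$ listed, and no others. It meets $e_0$ once, transversally, when $e_0$ is present, and it meets no other exceptional curve.
\end{lma}

\begin{proof}
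A stabilizer embeds in $U(2)$, so it contains none of $A_4$, $7{:}3$ and $3^2{:}2$. Nor is it $(\ZZ/3)^2$. In case (3) this is assumed. In $A_6$, such a subgroup would have exactly three fixed points by Corollary \ref{fixed}. Its normalizer acts on them through $\ZZ/4$, so would fix one; but the normalizer contains $3^2{:}2$. All remaining subgroups of $H$ are cyclic or dihedral.

\smallskip\noindent$\bullet$ \emph{Elements of order $n=3,4,5$.}
Such an element $g$ generates a maximal cyclic subgroup and is inverted by an involution. That involution fixes one of the isolated fixed points of $g$, since their number is odd. At this point $D_{2n}$ acts by a reflection representation. By Corollary \ref{fixed}, $g$ is $\operatorname{diag}(1,\epsilon,\epsilon^{-1})$ for a primitive $n$-th root of unity $\epsilon$. Its other two fixed points have type $\frac1n(1,2)$ and are exchanged by the involution.

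Their stabilizers normalize $\langle g\rangle$. If $n=3$ and $H$ is $3^2{:}2$ or $A_6$, the centralizer of $g$ permutes the three fixed points transitively. They then all lie in one orbit with stabilizer $D_6$. Otherwise the normalizer is $D_{2n}$, and we get one orbit with stabilizer $D_{2n}$ and one with stabilizer $\ZZ/n$. There are four conjugacy classes of subgroups of order $3$ in $3^2{:}2$, and two in $A_6$. In all other cases there is one class of cyclic subgroups of each order that occurs.

\smallskip\noindent$\bullet$ \emph{Elements of order $7$.}
The normalizer $7{:}3$ has no fixed point, so $g$ has three isolated fixed points. Since $g$ is conjugate to $g^2$, its six tangent weights are permuted by doubling. Up to an affine map, a triple in $\ZZ/7$ is $\{0,1,2\}$ or $\{0,1,3\}$, and only the second has this property. We get one orbit of type $\frac17(1,3)$.

\smallskip\noindent$\bullet$ \emph{Involutions.}
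The stabilizer of the centre of an involution is its centralizer. This is $\ZZ/2$, $D_4$, $D_8$, $D_8$ in the four cases. A point fixed by $D_4$ is the centre of one of its involutions. Every remaining point with non-trivial stabilizer lies on just one axis and has stabilizer $\ZZ/2$.

\smallskip
The quotient $\CC^2/D_{2n}$ is smooth, with branch curve $v^2=u^n$. The types $\frac12(1,1)$, $\frac13(1,2)$, $\frac15(1,2)$ and $\frac17(1,3)$ resolve to $[2]$, $[2,2]$, $[2,3]$ and $[2,2,3]$. The type $\frac14(1,2)$ contains a reflection. Its quotient resolves to the $(-2)$-sphere $e_0$, which the axis meets once. Finally, $R$ is the image of a single axis.
\end{proof}

\subsection{Classification of the curves of small degree}
We have $b_1(Z)=0$ and $b^+(Z)=1$. Let $h\in H^2(Z;\QQ)$ be the class orthogonal to the exceptional curves which corresponds to the class of a line in $X$. Then $h^2=1/|H|$.

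For an exceptional curve $e$, let $e^*$ be the rational combination of exceptional curves with $e^*\cdot e=-1$ and $e^*\cdot e'=0$ for $e'\ne e$. Its coefficients are non-negative. An irreducible $J$-curve $C$ which is not exceptional has class
\begin{equation}\label{class}
C=\kappa h-\sum_e (C\cdot e)\,e^*,\qquad C\cdot e\ge0 .
\end{equation}
Here $\kappa$ is a positive integer, the degree of its pull-back to $X$. The ramification formula gives
\begin{equation}\label{K}
K=-(3+r)h-\sum_e a_e e,\qquad R=2rh-\tfrac12e_0,
\end{equation}
where $e_0$ is omitted when absent. The coefficients $a_e$ vanish outside the chain containing $S$. On that chain we have:
$$\begin{array}{c|cccc}
\text{chain}&[\underline2]&[\underline2,3]&[2,\underline2,3]&[2,\underline3]\\ \hline
(a_e)&0&\frac15(1,2)&\frac17(1,2,3)&\frac15(1,2)\\[2pt]
S^*&\frac12&\frac15(3,1)&\frac17(3,6,2)&\frac15(1,2)
\end{array}$$

By \eqref{K}, $K\cdot C<0$ for every non-exceptional $C$. So by adjunction, \emph{every non-exceptional curve of negative square is an embedded $(-1)$-sphere}. In the language of \cite{LL}, $J$ lies in the prime subset labelled by the exceptional curves.

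Put $F=kh-S^*$, with $k$ as in Table \ref{T}. The two tables give
\begin{equation}\label{F}
F^2=0,\qquad K\cdot F=-2,\qquad F\cdot S=1,\qquad F\cdot R=3,\qquad F\cdot e=0\ \ (e\ne S).
\end{equation}

\begin{prp}\label{exists}
The class $F$ is represented by an embedded $J$-sphere.
\end{prp}

\begin{proof}
First, $F$ is integral. In the last three rows of Table \ref{T},
$$\tfrac k6(-2K-R)-F=\Big(\tfrac k3\sum a_ee+S^*\Big)+\tfrac k{12}e_0 .$$
The bracket has coefficients $(1,1)$, $(1,2,2)$ and $(1,2)$ respectively, and $k=12$ when $e_0$ is present. In the first row the intersection form is unimodular and indefinite of rank $2$, and it represents $-2$. So it is the even form. Its primitive isotropic vectors pair with $S$ to $\pm1$, and $F$ is one of them.

The class $h$ is non-negative on $J$-curves, and $(K-F)\cdot h<0$. By Theorem \ref{SW}, a cycle in the class $F$ passes through any given point. There are only countably many curves of negative square, so we can choose the point on none of them. The component $C$ through it has $C^2\ge0$, and $\kappa\le k$ in \eqref{class}. Since $C^2\le k^2/|H|<1$, we get $C^2=0$. Hence
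$$k^2\ \ge\ \kappa^2=-|H|\Big(\sum(C\cdot e)e^*\Big)^2\ \ge\ \sum(C\cdot e)^2q_e,\qquad q_e:=-|H|(e^*)^2 .$$
In the order of Table \ref{T}, the numbers $q_e$ are
$$(\underline9),\qquad(40,40,\underline{36},24),\qquad(84,112,112,120,\underline{144},72),\qquad(180,216,\underline{144}).$$
In each list, the sum of two entries exceeds $k^2$, and so does four times any entry. Therefore $C$ meets exactly one exceptional curve $e$, once, and $\kappa^2=q_e$. Only the underlined entries are squares. So $C$ is in the class $F$, and it is an embedded sphere by adjunction.
\end{proof}

The class $F$ is $G$-invariant, and so is its ruling.

\begin{prp}\label{fibres}
The ruling has one reducible fibre for each $m$ in Table \ref{T}. It is the chain $[2,1,2]$ with multiplicities $(1,2,1)$ if $m=2$, and the chain $[3,1,2,2]$ with multiplicities $(1,3,2,1)$ if $m=3$.
\end{prp}

\begin{proof}
There are $b_2(Z)-2$ exceptional curves other than $S$. By \eqref{F} they all lie in reducible fibres. Each reducible fibre also has a non-exceptional component, since $F\cdot h>0$. By Theorem \ref{ruling}(2) it has exactly one, say $C$, and this is a $(-1)$-sphere.

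The exceptional curves other than $S$ form chains $[2]$, $[3]$ and $[2,2]$, with at most one $[3]$. If $C$ has multiplicity $m$ in the fibre, then $F/m$ is the projection of $C$ orthogonal to these chains. So the projection raises the square from $-1$ to $0$. Meeting a chain $[2]$, $[3]$ or $[2,2]$ once contributes $\frac12$, $\frac13$ or $\frac23$ respectively. Meeting a chain more than once contributes more than $1$. The only possibilities are $\frac12+\frac12$ and $\frac13+\frac23$. Pairing with $K$ gives $m=2$ and $m=3$.
\end{proof}

\subsection{The position of the branch curve}
Call a fibre \emph{special} if it is reducible or contains a singular point of $R$. By Lemma \ref{int}(2), we make $J$ integrable near the special fibres. The change is supported away from $R$ and the exceptional curves, so it lifts to $X$. The ruling is now a smooth map $p:Z\to B\cong S^2$, holomorphic over small discs about the special values.

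\begin{prp}\label{position}
The curve $R$ meets the fibres as follows.
\begin{enumerate}
\item It meets each non-special fibre transversally in three points.
\item It meets the $(-1)$-sphere of each reducible fibre once, transversally, away from the nodes of the fibre.
\item At a singular point $v^2=u^n$ it has intersection number $2$ with the fibre, which is smooth. If $z$ is a coordinate on $B$ centred at this fibre, the two colliding points of $R$ satisfy $(y_1-y_2)^2=\text{unit}\cdot z^n$.
\end{enumerate}
\end{prp}

\begin{proof}
The normalization of $R$ is a sphere, and $p$ restricts to a branched covering of degree $3$ on it. So the total ramification is $4$.

By \eqref{F} and Lemma \ref{data}, $R$ has intersection number $1$ with the $(-1)$-sphere of each reducible fibre. That fibre therefore contains no singular point of $R$, and contributes at least $m-1$ to the ramification. Each singular point with $n$ odd contributes at least $1$. In every row of Table \ref{T},
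$$\sum(m-1)+\#\{n\text{ odd}\}=4 .$$
So these bounds are attained and there is no other ramification. This proves (1), (2) and the first assertion of (3). The last assertion is the Weierstrass form of the singularity.
\end{proof}

\section{The cross-ratio and the proofs of the main results}

\subsection{Maps of maximal degree to the thrice-punctured sphere}
Let $U=\CP^1\setminus\{0,1,\infty\}$, with its usual action of $S_3$.

\begin{lma}\label{kneser}
Let $\Sigma$ be a connected oriented punctured surface. Suppose it has a complex structure near the punctures and near a finite set $P$. Let a finite group $\Gamma$ act, preserving these data. Let $\lambda:\Sigma\to U$ be smooth and equivariant for a homomorphism $\Gamma\to S_3$. Assume that near each puncture $\lambda$ is holomorphic and tends to $0$, $1$ or $\infty$, and that
$$\deg\lambda=-\chi(\Sigma)>0 .$$
Then there is a smooth equivariant homotopy $\lambda_s$, constant near the punctures, from $\lambda$ to an orientation-preserving covering $\lambda_1$ which is holomorphic near $P$.
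\end{lma}

\begin{proof}
First ignore $\Gamma$. Put $d=\deg\lambda$, and make $\lambda$ transverse to the three real intervals of $U$. Orient their preimage as the boundary of the preimage of the upper half-plane. By the form of $\lambda$ at the punctures, the preimage of each interval consists of circles and $d$ arcs. Each arc joins punctures lying over the two ends of the interval.

Cut $\Sigma$ along these $3d$ arcs. Each boundary cycle of the resulting pieces runs over the three intervals in cyclic order, so it has at least three sides. There are $6d$ sides in all, hence at most $2d$ boundary cycles. Therefore
$$\chi(\Sigma)=\sum\chi(\text{pieces})-3d\le-d .$$
Equality holds, so the pieces are $2d$ triangles. Mapping them to the two half-planes gives a covering which agrees with $\lambda$ near the punctures. It is homotopic to $\lambda$ on the arcs, and then everywhere since $U$ is aspherical.

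Now let $\Pi$ be the group of all lifts of elements of $\Gamma$ to the universal cover $\widetilde\Sigma$. It is a Fuchsian group of finite covolume for a suitable invariant metric. A lift $\tilde\lambda:\widetilde\Sigma\to\mathbb H^2$ is equivariant for a homomorphism $\rho:\Pi\to PSL_2(\ZZ)$. By the above, $\rho$ is injective on $\pi_1(\Sigma)$. Its kernel is thus a finite normal subgroup of $\Pi$, and is trivial. So $\rho$ is a type-preserving isomorphism onto a subgroup of finite index.

By the Fenchel--Nielsen theorem \cite{ZVC}, such an isomorphism is induced by a diffeomorphism $\phi:\widetilde\Sigma\to\mathbb H^2$. It preserves orientation because $d>0$. Near each cusp of $\Pi$, both $\phi$ and $\tilde\lambda$ induce embeddings of a punctured disc. After an equivariant isotopy we may assume that $\phi=\tilde\lambda$ near the cusps, and that $\phi$ is holomorphic near the preimage of $P$. The geodesic homotopy from $\tilde\lambda$ to $\phi$ descends to $\lambda_s$.
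\end{proof}

\subsection{The invariant complex structure}

\begin{prp}\label{primitive}
In cases (3) and (4) of Lemma \ref{cases}, the $G$-surface $X=\CP^2$ is standard.
\end{prp}

\begin{proof}
Let $\bar Z$ be obtained from $Z$ by contracting all exceptional curves except $S$. Let $\bar X\to\bar Z$ be the normal $H$-cover extending $X\to Y$. Then $\bar X\to X$ contracts the curves over $S$ and is an isomorphism elsewhere. The minimal resolution $\widehat X$ of $\bar X$ is obtained from $X$ by equivariant blow-ups. All of this takes place where $J$ is integrable. We verify the hypothesis of Proposition \ref{blow}(2) for $\widehat X$.

\smallskip\noindent{\bf Step 1: base change.}
The orderings of the three points of $R$ in a non-special fibre form an $S_3$-covering. It is connected, because $R$ is irreducible and the monodromy at a singular point with $n$ odd is a transposition. The monodromy about a reducible fibre has order $m$. Fill in the points over the reducible fibres, with local coordinate $\zeta=z^{1/m}$. Call the resulting punctured surface $\Sigma$, and call the set of added points $P$. The group $\Gamma=G\times S_3$ acts on $\Sigma$, and on the normalized pull-backs $Z_\Sigma$ and $X_\Sigma$ of $\bar Z$ and $\bar X$.

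A reducible fibre arises from a product by blowing up one point off $S$, and then nodes. These blow-ups are toric. It follows that near this fibre
$$\bar Z=(\text{disc}\times\CP^1)/(\ZZ/m),\qquad(\zeta,w)\mapsto(\epsilon\zeta,\epsilon^{\pm1}w),\qquad S=\{w=\infty\},$$
where $\epsilon=e^{2\pi i/m}$. By Proposition \ref{position}(2), the preimage of $R$ meets $\{\zeta=0\}$ in a free orbit, together with the point $w=0$ when $m=2$. These are three distinct finite points.

Thus $Z_\Sigma\to\Sigma$ is a smooth bundle of Riemann spheres with four disjoint sections. Uniformizing the fibres identifies it with $\Sigma\times\CP^1$, in such a way that $S$ becomes $\infty$ and $R$ becomes $0,1,\lambda$. Here $\lambda:\Sigma\to U$ is smooth and equivariant. The identification is holomorphic near $P$ and near the punctures. An element of $\Gamma$ acts on the fibres by the affine map that renormalizes the permuted triple. This map depends holomorphically on the value of $\lambda$.

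The cover $X_\Sigma\to Z_\Sigma$ is branched only along the four sections, since it cannot branch at an isolated smooth point. It is obtained locally by taking roots of $w$, $w-1$, $w-\lambda$ and $1/w$. This describes its smooth structure as well, because two fibrewise holomorphic defining functions of a section differ by a smooth unit.

The quotient $X_\Sigma/S_3$ is $\bar X$ with the fibres over the singular points of $R$ removed. The group $S_3$ acts freely outside a finite set $Q$. The image of $Q$ is the singular set of $\bar X$, so $Q$ lies over the section $\infty$.

\smallskip\noindent{\bf Step 2: the degree.}
Consider the punctures at which $\lambda\to0$, and apply Proposition \ref{position}(3). A singular point with $n$ even gives two of them, each of local degree $n/2$. A singular point with $n$ odd gives one, of local degree $n$. Hence
$$\deg\lambda=\sum n,\qquad-\chi(\Sigma)=6\Big(\#\{\text{singular points of }R\}-2+\sum\big(1-\tfrac1m\big)\Big).$$
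In the four rows of Table \ref{T}, both numbers equal $12$, $10$, $7$ and $15$ respectively. So Lemma \ref{kneser} provides a homotopy $\lambda_s$.

\smallskip\noindent{\bf Step 3: the complex structure.}
Use $\lambda_s$ to define four sections and a $\Gamma$-action on $[0,1]\times\Sigma\times\CP^1$. The branched cover $X_\Sigma$ and its $\Gamma$-action extend uniquely over $[0,1]$. We obtain a smooth bundle $\mathcal X\to[0,1]\times\Sigma$ of closed surfaces, with $\mathcal X_0=X_\Sigma$.

Give $\Sigma$ the complex structure pulled back by $\lambda_1$. It is invariant, and it agrees with the given one near $P$ and the punctures. Then $\mathcal X_1$ is a complex surface on which $\Gamma$ acts holomorphically. Choose an invariant lift of $\partial_s$ to $\mathcal X$ which is tangent to the preimages of the sections and is the trivial lift near the punctures. Its flow gives an equivariant bundle isomorphism $\Psi:X_\Sigma\to\mathcal X_1$, holomorphic near the punctures.

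We may also make $\Psi$ holomorphic near $Q$. At a point of $Q$, both surfaces have holomorphic coordinates $(\zeta,t)$ in which the stabilizer acts diagonally and the curve over $\infty$ is $\{t=0\}$. In these coordinates $\Psi(\zeta,t)=(\zeta,f(\zeta,t))$ with $f(\zeta,0)=0$. Rescaling deforms this germ to its linear part. The linear part can be deformed equivariantly to the identity, since the centralizer of a rotation group in $GL_2^+(\RR)$ is connected. Cut off this isotopy.

Pull back the complex structure by $\Psi$ and divide by $S_3$. The result agrees with $J$ near the removed fibres and near the singular points of $\bar X$. So it defines a $G$-invariant integrable structure $J'$ on $\widehat X$. The fibres and all exceptional curves of $\widehat X\to X$ are $J'$-holomorphic, with their given orientations.

\smallskip\noindent{\bf Step 4: a common taming form.}
Let $\widehat\w$ tame $J$ on $\widehat X$. Choose an orbifold area form on $B$ which equals $dd^c|\zeta|^2$ near the reducible values, and let $\tau$ be its pull-back. The form $\tau$ is smooth away from the curves $E'$ contracted by $\widehat X\to\bar X$. It is non-negative on $J$-lines and $J'$-lines. Wherever $J'\ne J$, it vanishes only on the lines tangent to the fibres, and $\widehat\w$ is positive on these. By Lemma \ref{thurston}, and since $J'=J$ near $E'$, some $\widehat\w+c\tau$ tames both structures on $\widehat X\setminus E'$.

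Choose a small compact neighbourhood $V$ of $E'$ on which $J'=J$. There $\tau=dd^cu$, where $u=|\zeta|^2\ge0$ is continuous, smooth off $E'$, and zero on $E'$. Choose a smooth function $\psi$ on $V$ which is positive on $E'$ and negative on $\partial V$. For small $\delta>0$, the form $\widehat\w+\delta\,dd^c\psi$ tames $J$ on $V$. Replace $cu$ by a regularized maximum of $cu$ and $\delta\psi$. This function equals $\delta\psi$ near $E'$ and $cu$ near $\partial V$. We obtain a smooth closed form on $\widehat X$ which tames both $J$ and $J'$.
\end{proof}

\subsection{Proofs of Theorem \ref{main}, Corollary \ref{classes} and Theorem \ref{rational}}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{cases}. Case (1) is Corollary \ref{fixed}. The action is standard in case (2) by Proposition \ref{cycle}, and in cases (3) and (4) by Proposition \ref{primitive}. Lemma \ref{moser} finishes the proof.
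\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
Surjectivity is Theorem \ref{main}. Suppose a symplectomorphism intertwines two linear actions. It lifts to a connection-preserving automorphism of $\mathcal O(1)$, and so identifies the two circle extensions of $G$ acting on $\mathcal O(1)$. The equivariant Riemann--Roch character of $\mathcal O(1)$ does not depend on the invariant compatible almost complex structure. For a linear action it is the character of $(\CC^3)^*$. So the two projective representations are unitarily equivalent.
\end{proof}

For Theorem \ref{rational} we use the following result of Chen, Li and Wu \cite{CLW}. Let $G$ act symplectically on $\CP^2\#N\overline{\CP^2}$ with $N\ge2$. Suppose there is no non-empty invariant union of disjoint symplectic $(-1)$-spheres. Then one of the following holds:
\begin{itemize}
\item for some invariant compatible $J$ there is an invariant ruling whose reducible fibres are pairs of $(-1)$-spheres;
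\item the surface is monotone, $3\le N\le8$, and the invariant part of $H^2$ has rank one.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{rational}]
By Lemma \ref{moser} it suffices to show that $X$ is standard. Suppose there is an invariant union of disjoint symplectic $(-1)$-spheres. Choose an invariant tamed $J$ which makes them holomorphic and is integrable near them, and contract them. By Lemma \ref{tame} and Proposition \ref{blow}(1), we may replace $X$ by the result. So we may assume that there is no such union.

If $X=\CP^2$, use Theorem \ref{main}. If $X$ is a sphere bundle, every tamed $J$ has a ruling \cite{Mc}. If this ruling is invariant, use Proposition \ref{conic}. Otherwise $G$ permutes two rulings, which identify $X$ with a product $B_1\times B_2$. An invariant complex structure on $B_1\sqcup B_2$ then gives an invariant product structure, and a product symplectic form tames both it and $J$.

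In the first alternative of \cite{CLW}, use Proposition \ref{conic}. In the second, our hypothesis leaves only $N=3$. The six exceptional classes have minimal area, so their $J$-representatives are embedded and form an invariant hexagon. Since $G$ fixes none of the three classes $D_i+D_{i+1}$, it contains a rotation by a third of a turn. So Proposition \ref{cycle} applies.

Finally, let $G$ act effectively on a monotone surface with $4\le N\le8$. A homologically trivial element descends to $\CP^2$ and fixes $N$ points. No three of them lie on a $J$-line, whose proper transform would have non-positive area. By Corollary \ref{fixed} the element is trivial. Hence $G$ embeds in the group of isometries of $H^2$ fixing $K$, which is a subgroup of $W(E_8)$.
\end{proof}

\subsection{Some remarks}
Theorem \ref{rational} does not settle the monotone minimal models with $7\le\chi\le11$. It also gives a K\"ahler form only after a deformation of $\w$. When $H^2(X)^G$ has rank one, the Moser argument shows that $\w$ itself is K\"ahler for an invariant complex structure. Our arguments say nothing about smooth actions that preserve no symplectic form.

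\end{document}
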